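\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\bb}{\mathbb{B}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\G}{\mathbf{G}}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\title{Shimura curves on compact nonarithmetic ball quotients with quadratic trace field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which compact complex hyperbolic surfaces with quadratic trace field contain a totally geodesic curve, without assuming arithmeticity. They are exactly those defined by a hermitian form over a field. A nonarithmetic surface of this kind always contains disjoint embedded Shimura curves whose lifts partition the rational points of the boundary sphere. A similar statement holds in every dimension. The same circle of ideas shows that the Hilbert modular group of any real quadratic field is a finite union of double cosets of a free group and a closed surface group.
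\end{abstract}

\maketitle

\section{Introduction}

A basic problem about a quotient $X=\Gamma\backslash\bb^n$ of the complex ball is to recognize from its geometry whether the lattice $\Gamma$ is arithmetic. For fake projective planes this was done by Klingler and Yeung \cite{Kl,Ye}. Di Cerbo and Stover \cite{DS} did it for the smallest surfaces with a smooth toroidal compactification, by analyzing the curves these surfaces must contain. Nonarithmetic lattices remain poorly understood. For $n\ge2$ only finitely many commensurability classes are known, all with $n=2$ or $3$ (see \cite{DM,DPP,Yu}).

Totally geodesic subvarieties separate the two cases. Bader--Fisher--Miller--Stover \cite{BFMS} and Baldi--Ullmo \cite{BU} proved that a nonarithmetic ball quotient has only finitely many maximal ones, and Hu--Zhang \cite{HZ} bounded their number linearly in the volume. These are upper bounds. The known nonarithmetic examples do contain geodesic subvarieties, because they are built from complex reflections, but we know of no earlier result forcing such a subvariety to exist. This paper proves one.

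Recall that $\Gamma$ determines a totally real field $k$, its adjoint trace field, and a $k$-form $\G$ of $\SU(n,1)$. We say that $X$ is of the \emph{first type} if $\G=\SU(V,h)$ for a hermitian space over a CM extension $K/k$. In that case the isotropic lines of $V$ are the \emph{rational points} of $\partial\bb^n$. By a \emph{Shimura curve} we mean a closed totally geodesic complex curve whose group is arithmetic with trace field $\qq$.

\begin{theorem}\label{main}
Let $X$ be a smooth compact complex hyperbolic surface with quadratic trace field. Then $X$ contains a closed totally geodesic complex curve if and only if it is of the first type.

If $X$ is nonarithmetic and of the first type, then it contains pairwise disjoint embedded Shimura curves $Z_1,\dots,Z_r$, with $r\ge1$, such that every rational point of $\partial\bb^2$ lies on the boundary of exactly one lift of $Z_1\cup\dots\cup Z_r$.
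\end{theorem}

For arithmetic surfaces the first assertion is well known (see \cite{MT}). There the curves come from the integral points of a subgroup of $\G$. A nonarithmetic lattice has infinite index in $\G(\OO_k)$, so that construction is not available. The second assertion is the case $n=2$ of the following.

\begin{theorem}\label{higher}
Let $X=\Gamma\backslash\bb^n$, $n\geq 2$, be smooth, compact and of the first type, with $\G(k\otimes\rr)\cong\SU(n,1)\times\SU(n,1)$. Then $X$ contains pairwise disjoint, proper, embedded, closed complex totally geodesic submanifolds $Z_1,\dots,Z_r$, with $r\ge1$, such that:
\begin{enumerate}
\item each $Z_i$ is arithmetic with trace field $\qq$;
\item every rational point of $\partial\bb^n$ lies on the boundary of exactly one lift of $Z_1\cup\dots\cup Z_r$;
\item every rational point is fixed by a loxodromic element of $\Gamma$ whose closed geodesic lies on a Shimura curve.
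\end{enumerate}
Moreover, the Picard number of $X$ is at least two.
\end{theorem}

This gives an arithmeticity criterion.

\begin{corollary}\label{criterion}
Let $X$ be a smooth compact complex hyperbolic surface of the first type with quadratic trace field. If $X$ contains no embedded totally geodesic complex curve, or if it has Picard number one, then it is arithmetic.
\end{corollary}

The $Z_i$ are components of the locus where a natural holomorphic map between two balls fails to be a strict contraction. When this locus is empty, one can obtain a factorization of the ambient arithmetic group instead (Proposition \ref{product}). In dimension one this has the following consequence.

\begin{theorem}\label{hilbert}
For every real quadratic field $k$, the group $\SL_2(\OO_k)$ contains a finitely generated free group $\Phi$, a closed surface group $\Sigma$, and elements $\lambda_1,\dots,\lambda_m$, such that each of its elements is uniquely a product $\varphi\lambda_i s$ with $\varphi\in\Phi$ and $s\in\Sigma$.
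\end{theorem}

We borrow several ideas. The holomorphic map is a modular embedding in the sense of Cohen--Wolfart \cite{CW}, and we obtain it from the variation of Hodge structure used in \cite{BU}. The use of a height that decreases along a geodesic ray is due to McMullen \cite{Mc22}. He applied it to Fuchsian groups with quadratic trace field, where rational points are cusps, as Leutbecher \cite{Le} had found for the Hecke group of order five. We apply it to compact manifolds, where there is no cusp for the ray to enter. The fixed point argument behind Theorem \ref{hilbert} is modeled on one of Gu\'eritaud--Kassel \cite{GK}.

Our results fall short of the main open problems in the subject. We do not decide whether nonarithmetic lattices exist for $n\ge4$, nor whether the ball quotients of least volume are arithmetic in every dimension. The restriction to quadratic fields is essential to the method.

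The paper is organized as follows. Section \ref{prelim} collects known results. Section \ref{map} constructs the holomorphic map and describes its isometric locus $Z$. Section \ref{first} treats lattices of the first type, and Section \ref{empty} the case $Z=\emptyset$. Theorem \ref{main} is proved in Section \ref{end}.

\section{Preliminaries}\label{prelim}

Let $h$ be a complex hermitian form of signature $(n,1)$, and $\bb$ its ball of negative lines. We represent points by vectors with $h(x,x)=-1$, and normalize the distance by $\cosh d(x,y)=|h(x,y)|$. Each $x\in\bb$ defines a norm
\[
\|v\|_x^2=h(v,v)+2|h(v,x)|^2 .
\]
If $v\neq0$ is isotropic, then $x\mapsto\log\|v\|_x$ is a Busemann function. It is $1$-Lipschitz, and it decreases with unit speed along every geodesic tending to $[v]$.

Let $\Gamma\subset\PU(n,1)$ be a torsion-free cocompact lattice, $n\ge2$, and let $k=\qq(\tr\Ad\Gamma)$. We use the following facts (see \cite[\S\S1.3, 2.2, 2.3]{BU} and \cite[Thm.\ 1.5]{BFMS}).
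\begin{itemize}
\item The field $k$ is totally real, and $\Gamma$ is a Zariski dense subgroup of $\G^{\mathrm{ad}}(k)$.
\item The group $\G$ is the special unitary group of a central simple algebra of degree $n+1$ over a CM extension $K/k$.
\item A normal subgroup $\Gamma_0$ of finite index in $\Gamma$ lifts to $\G(\OO_k)$.
\item The lattice $\Gamma$ is arithmetic if and only if $\G$ is compact at every real place but the given one.
\end{itemize}
The last criterion holds in any dimension for lattices with integral adjoint traces \cite[Cor.\ 12.2.8]{DM}. In particular, a lattice whose adjoint traces lie in $\zz$ is arithmetic.

We also need a standard consequence of Ratner's theory.

\begin{theorem}[\cite{Ra}, \cite{MS}]\label{ratner}
Let $X$ be a compact complex hyperbolic manifold. Let $I\subset T^1X$ be a closed set that is a union of unit tangent bundles of complete complex geodesics. Then $I$ is a finite union of unit tangent bundles of closed immersed complex totally geodesic submanifolds.
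\end{theorem}

Indeed, Ratner's theorem for $\SU(1,1)$ shows that the closure of each of the given unit tangent bundles has this form; see \cite[Lemmas 2.7 and 8.2]{BFMS} for the intermediate groups. By Mozes--Shah, an infinite sequence of distinct such submanifolds has a subsequence contained and equidistributed in a larger one. Since $I$ is closed, it therefore contains only finitely many maximal ones.

\section{The conjugate ball}\label{map}

In this section and the next, $n\ge2$ and $\G(k\otimes\rr)\cong\SU(n,1)\times\SU(n,1)$. Write $(V_1,h_1)$ and $(V_2,h_2)$ for the standard representations of the two factors, and $\bb_1,\bb_2$ for their balls, so that $X=\Gamma\backslash\bb_1$. The action of $\Gamma$ on $\bb_2$ is faithful and Zariski dense.

\begin{proposition}\label{holomorphic}
After possibly replacing $V_2$ by its complex conjugate, there is a $\Gamma$-equivariant holomorphic map $f:\bb_1\to\bb_2$.
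\end{proposition}

\begin{proof}
By Weil \cite{We}, $H^1(\Gamma_0,\mathfrak{sl}(V_1))=0$, and Galois conjugation gives the same for $V_2$. Thus $V_2$ is a rigid irreducible local system on $X_0=\Gamma_0\backslash\bb_1$. It underlies a polarized complex variation of Hodge structure \cite[Lemma 4.5]{Si}.

By irreducibility, the polarization is a real multiple of $h_2$, the nonzero Hodge bundles are consecutive, and the Higgs field between consecutive ones is nonzero. The sign of $h_2$ alternates on the Hodge bundles. Hence the decomposition is
\[
V_2=A_x\oplus\ell_x\oplus B_x ,
\]
in decreasing order of Hodge type, where $\ell_x$ is a negative line. Put $f(x)=\ell_x$. The Hodge decomposition of an irreducible local system is unique up to a shift, so $f$ is equivariant under all of $\Gamma$. If $A=0$ or $B=0$, then $f$ is holomorphic or antiholomorphic and we are done.

Suppose that $A$ and $B$ are both nonzero. Locally the Higgs field consists of $1$-forms $\alpha_i$, the entries of $A\to\ell\otimes\Omega^1$, and $1$-forms $\beta_j$, the entries of $\ell\to B\otimes\Omega^1$. Integrability gives $\beta_j\wedge\alpha_i=0$, so the $\alpha_i$ are proportional to one another. The holomorphic map
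\[
c:\bb_1\longrightarrow\mathbb{P}(U),\qquad c(x)=\det A_x,\qquad U={\textstyle\bigwedge}^{\operatorname{rk}A}V_2,
\]
therefore has generic rank one. Every finite index subgroup of $\Gamma_0$ acts irreducibly on $U$, so the image of $c$ spans $U$. Let $N=\dim U\geq3$.

We use the classical invariants of a projective curve \cite{Wi}. Given a local parameter $t$, a lift of $c$ with constant Wronskian satisfies an equation
\[
c^{(N)}+a_2c^{(N-2)}+\dots+a_Nc=0 .
\]
There are differentials $q_j=Q_j\,dt^j$, $3\le j\le N$, with $Q_j$ a differential polynomial in the $a_i$, that do not depend on $t$. They all vanish exactly when $c$ lies on a rational normal curve. That would put the projective image of $\Gamma_0$ in a copy of $\mathrm{PGL}_2$, against Zariski density. So some $q_j$ is nonzero.

Now use a parameter $s$ with $ds^j=q_j$. It is unique up to translations and $j$-th roots of unity, so the corresponding $a_i^j$ are single valued and $\Gamma_0$-invariant. They are rational expressions in the affine coordinates of $c$ and their derivatives with respect to one nonconstant coordinate. Thus they are meromorphic functions on $X_0$.

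If all of them are constant, then locally $c(s)=[e^{sM}c_0]$ for a nonscalar traceless matrix $M$. This matrix is determined by the curve up to a $j$-th root of unity, and it is unchanged by analytic continuation. A finite index subgroup of $\Gamma_0$ then commutes with $M$, which contradicts Schur's lemma.

Hence some $\phi=a_i^j$ is nonconstant, and $c$ is locally constant along the general level set of $\phi$. Resolve the indeterminacy of $\phi$, and let $Y$ be a general fiber of the Stein factorization. The image $\Delta$ of $\pi_1(Y)$ is a normal subgroup of $\Gamma_0$, independent of $Y$. It is nontrivial, since $\bb_1$ contains no compact subvariety of positive dimension. The group $\Delta$ preserves every lift of $Y$, so it fixes $c(x)$ for general $x$, and hence for all $x$. The image of $c$ is connected and spans $U$, so $\Delta$ acts on $U$ by scalars. It then acts trivially on $\bb_2$, which contradicts faithfulness.
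\end{proof}

By the Schwarz lemma, $|df(u)|\le|u|$ for every tangent vector $u$. Therefore
\[
E_x=\{u\in T_x\bb_1:\ |df(u)|=|u|\}
\]
is the kernel of a semidefinite hermitian form, and so is a complex subspace. Define the \emph{isometric locus} $Z\subset X$ to be the image of $\{x:E_x\ne0\}$.

\begin{proposition}\label{locus}
The set $Z$ is a finite, possibly empty, disjoint union of embedded closed complex totally geodesic submanifolds. The map $f$ sends each of their lifts isometrically onto a totally geodesic subball of $\bb_2$.
\end{proposition}

\begin{proof}
Suppose that $E_x\ne0$, and let $S_x$ be the subball through $x$ tangent to $E_x$. Use unit ball coordinates with $x=0$ and $f(x)=0$. For a unit vector $u\in E_0$, the equality case of the Schwarz lemma gives $\langle f(zu),df_0u\rangle=z$. The component of $f(zu)$ orthogonal to $df_0u$ has squared norm less than $1-|z|^2$, so it vanishes by the maximum principle. Thus $f$ is a linear isometry on $S_x$.

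For $y\in S_x$ it follows that $S_x\subseteq S_y$. Then $x\in S_y$, and so $S_x=S_y$. The subballs $S_x$ therefore partition the preimage of $Z$.

Apply Theorem \ref{ratner} to the set of unit vectors in the spaces $E_x$. We obtain finitely many closed submanifolds whose lifts have the same unit tangent vectors, in total, as the $S_x$. Each lift lies in some $S_x$. Each $S_x$ is a countable union of lifts, and so equals one of them. Hence there are finitely many $\Gamma$-orbits of subballs $S_x$, each with cocompact stabilizer. Their images are embedded and disjoint because distinct $S_x$ do not meet.
\end{proof}

\section{The case of the first type}\label{first}

Now assume also that $\G=\SU(V,h)$, where $V$ is a vector space over $K$. For $v\in V$, write $v_1\in V_1$ and $v_2\in V_2$ for its two images. The quadratic form $h(v,v)$ over $k$ has $2n+2\ge6$ variables and is indefinite at both real places. By the Hasse--Minkowski theorem, rational points exist.

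Fix a $\Gamma_0$-invariant $\OO_K$-lattice $\mathcal{L}\subset V$. It is discrete in $V_1\times V_2$. For $x\in\bb_1$ and a nonzero isotropic vector $v\in\mathcal{L}$, define the height
\[
H(x,v)=\|v_1\|_x\,\|v_2\|_{f(x)} .
\]
Then $H(\gamma x,\gamma v)=H(x,v)$ for $\gamma\in\Gamma_0$, and $H(x,\epsilon v)=H(x,v)$ for $\epsilon\in\OO_k^\times$.

\begin{lemma}\label{height}
The height has the following properties.
\begin{enumerate}
\item If $x(t)$ is a unit speed geodesic tending to $[v_1]$, then $H(x(t),v)$ is nonincreasing. If it is constant, then $\dot x(t)\in E_{x(t)}$ for all $t$.
\item Let $C\subset\bb_1$ be compact and $R>0$. Up to $\OO_k^\times$, only finitely many $v$ satisfy $H(x,v)\le R$ for some $x\in C$.
\end{enumerate}
\end{lemma}

\begin{proof}
The properties of Busemann functions recalled in Section \ref{prelim} give
\[
\frac{d}{dt}\log H(x(t),v)\le-1+|df(\dot x(t))|\le0 ,
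\]
which proves (1). For (2), multiply $v$ by a power of the fundamental unit so that the ratio of the two factors of $H(x,v)$ lies in a fixed compact subset of $(0,\infty)$. Then both factors are bounded, and $v$ lies in a bounded subset of $\mathcal{L}$.
\end{proof}

\begin{proposition}\label{loxodromic}
For every nonzero isotropic $v\in V$ there are a loxodromic $\gamma\in\Gamma_0$ and a unit $\epsilon\in\OO_k^\times$ with $\gamma v=\epsilon v$. The axis of $\gamma$ lies in a lift of $Z$.
\end{proposition}

\begin{proof}
We may assume that $v\in\mathcal{L}$. Let $x(t)$ be a geodesic ray tending to $[v_1]$, and let $C$ be a compact set with $\Gamma_0C=\bb_1$. For each integer $j\ge0$, choose $\gamma_j\in\Gamma_0$ with $\gamma_jx(j)\in C$. Infinitely many of the $\gamma_j$ are distinct, and
\[
H(\gamma_jx(j),\gamma_jv)=H(x(j),v)\le H(x(0),v).
\]
By Lemma \ref{height}(2), there are $\gamma_i\ne\gamma_j$ with $\gamma_jv=\epsilon\gamma_iv$ for a unit $\epsilon$. The element $\gamma=\gamma_i^{-1}\gamma_j$ is loxodromic because $\Gamma$ is torsion-free and cocompact, and $[v_1]$ is an endpoint of its axis.

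Along this axis $H(\cdot,v)$ is monotone. It is also periodic, since
\[
H(\gamma x,v)=H(x,\epsilon^{-1}v)=H(x,v).
\]
Hence it is constant, and Lemma \ref{height}(1) shows that the axis lies in some $S_x$.
\end{proof}

In particular $Z\neq\emptyset$. Let $Z_1,\dots,Z_r$ be the components of $Z$ that have a lift with a rational boundary point.

\begin{lemma}\label{rational}
Each $Z_i$ is arithmetic with trace field $\qq$.
\end{lemma}

\begin{proof}
Let $S$ be a lift of $Z_i$, of dimension $m$, with a rational boundary point $[v_1]$. Let $\Gamma_S$ be its stabilizer in $\Gamma_0$, and let $W\subseteq V$ be the $K$-span of $\Gamma_Sv$. By the Borel density theorem, $\Gamma_S$ acts irreducibly on the linear span of $S$ in $V_1$. This span contains $W_1$, so it equals $W_1$. Thus $W$ is nondegenerate and absolutely irreducible, of dimension $m+1$.

The space $W_2$ contains the isotropic vector $v_2$, so its orthogonal complement is positive definite. Hence $W_2$ is the only irreducible $\Gamma_S$-submodule of $V_2$ on which $\Gamma_S$ is unbounded. By Proposition \ref{locus}, the linear span of $f(S)$ is such a submodule. So $f$ is an equivariant holomorphic isometry from the ball of $W_1$ onto the ball of $W_2$.

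It follows that the adjoint trace $|\tr(\gamma|_W)|^2-1\in\OO_k$ of any $\gamma\in\Gamma_S$ has the same value under the two embeddings of $k$. It therefore lies in $\zz$, and the criterion of Section \ref{prelim} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{higher}]
Proposition \ref{locus} shows that the $Z_i$ are embedded and disjoint. Lemma \ref{rational} gives (1), and it shows that $Z_i\ne X$, since $k\ne\qq$.

By Proposition \ref{loxodromic}, each rational point lies on the boundary of some lift. Distinct lifts of a compact embedded submanifold are a positive distance apart, whereas two subballs with a common boundary point contain rays at distance tending to zero. This proves (2).

For (3), take $\gamma$ and $\epsilon$ as in Proposition \ref{loxodromic}, and let $S$ and $W$ be as in Lemma \ref{rational}. By (2), $\gamma$ preserves $S$. The other endpoint of its axis is an eigenvector $u\in W$ with eigenvalue $\epsilon^{-1}$. The plane $P=Kv\oplus Ku$ is hyperbolic, so $P^\perp$ is definite at both real places. After replacing $\gamma$ by a power, we may therefore assume that it is trivial on $P^\perp$.

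By (1), the Lie algebra $\mathfrak{su}(W_1)$ has a $\qq$-structure for which $\Gamma_S$ acts as an arithmetic group. The eigenvalues of $\Ad\gamma$ on it are among $1,\epsilon^{\pm1},\epsilon^{\pm2}$, and $\epsilon^2+\epsilon^{-2}\in\zz$. So the sum of the eigenspaces for $\epsilon^{\pm2}$ is defined over $\qq$. This sum generates $\mathfrak{su}(P_1)$, which is thus defined over $\qq$ as well. By the theorem of Borel and Harish-Chandra, the disc of $P_1$ projects to a Shimura curve. It contains the closed geodesic of $\gamma$.

Finally, let $\omega_1,\omega_2$ be the K\"ahler forms of the two balls. Up to a common constant, $\omega_1$ and $f^*\omega_2$ are the Chern forms of the line bundles $K_X$ and $f^*K_{\bb_2}$ on $X$. They have the same nonzero integral over a curve in $Z$. If the Picard number were one, they would be cohomologous, and so
\[
\int_X(\omega_1-f^*\omega_2)\wedge\omega_1^{n-1}=0 .
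\]
The form $\omega_1-f^*\omega_2$ is semipositive, so it would vanish. Then $Z_1=Z=X$, a contradiction.
\end{proof}

\section{The case $Z=\emptyset$}\label{empty}

In this section we allow $n=1$ and noncompact quotients. Let $\Lambda$ be a group acting properly and by isometries on $\bb_1\times\bb_2$, preserving each factor. Consider two subgroups $\Gamma$ and $\Gamma'$ with the following properties.
\begin{itemize}
\item[(a)] There is a $\Gamma$-equivariant map $f:\bb_1\to\bb_2$ with $|df(u)|<|u|$ for all $u\ne0$. Its graph $F$ induces a proper map $\Gamma\backslash F\to\Lambda\backslash(\bb_1\times\bb_2)$.
\item[(b)] The group $\Gamma'$ acts cocompactly on $\bb_2$, and there is a $\Gamma'$-equivariant $1$-Lipschitz map $g:\bb_2\to\bb_1$, with graph $F'$.
\end{itemize}
For a compact quotient as in Section \ref{map}, condition (a) says precisely that $Z=\emptyset$.

\begin{proposition}\label{product}
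Under these assumptions, the set $\Gamma\backslash\Lambda/\Gamma'$ is finite, and so is every group $\lambda\Gamma\lambda^{-1}\cap\Gamma'$ with $\lambda\in\Lambda$.
\end{proposition}

\begin{proof}
By properness, the family of translates $\lambda F$, indexed by $\Lambda/\Gamma$, is locally finite. Since $\Gamma'$ acts cocompactly on $F'$, for each $R$ only finitely many $\Gamma'$-orbits of these translates come within distance $R$ of $F'$. It is thus enough to show that every $\lambda F$ meets $F'$ in exactly one point. Indeed, this gives finiteness of $\Gamma'\backslash\Lambda/\Gamma$, and $\lambda\Gamma\lambda^{-1}\cap\Gamma'$ fixes that point.

The set $\lambda F$ is the graph of $f_\lambda=\lambda f\lambda^{-1}$. Its intersections with $F'$ correspond to the fixed points of $T_\lambda=f_\lambda\circ g$ on $\bb_2$. This map strictly decreases distances, so it has at most one fixed point. Put
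\[
D(\lambda,y)=d(y,T_\lambda y),
\]
and note that $D(\gamma'\lambda,\gamma'y)=D(\lambda,y)$ for $\gamma'\in\Gamma'$.

Fix $\lambda$, and take a sequence $y_j$ minimizing $D(\lambda,\cdot)$. Choose $\gamma_j'\in\Gamma'$ so that the points $\gamma_j'y_j$ stay in a compact set. The graphs $\gamma_j'\lambda F$ then all meet a fixed compact set. After passing to a subsequence, they coincide and $\gamma_j'y_j$ converges. Hence $D(\lambda,\cdot)$ attains its minimum at some $y$. If $T_\lambda y\neq y$, then $D(\lambda,T_\lambda y)<D(\lambda,y)$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hilbert}]
Let $\Lambda=\SL_2(\OO_k)$, acting on a product of two discs. By McMullen \cite{Mc03} (see also Calta \cite{Ca}), there is a Teichm\"uller curve of genus two with trace field $k$. Its Veech group is a nonuniform lattice, and a finite index subgroup $\Phi$ of it is conjugate into $\Lambda$. We take $\Phi$ torsion-free, hence free of finite rank. The period map provides a $\Phi$-equivariant map $f$ between the two discs that is holomorphic or antiholomorphic.

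This map is not an isometry, since the trace field is not $\qq$. So it strictly contracts every nonzero tangent vector. Along a cusp of $\Phi$, a parabolic element has displacement tending to zero in the first disc, and hence in both. Therefore $\Phi\backslash F$ maps properly to the Hilbert modular surface, and (a) holds.

Next choose an indefinite quaternion division algebra over $\qq$ that is split by $k$, for instance one ramified at two primes inert in $k$. Its group of elements of norm one embeds in $\SL_2(k)$. Let $\Sigma$ be a torsion-free subgroup of finite index in the intersection of this group with $\Lambda$. Then $\Sigma$ is a closed surface group. By the Skolem--Noether theorem, its actions on the two discs are conjugate by an isometry $g$. Thus (b) holds.

By Proposition \ref{product}, $\Lambda$ is a finite disjoint union of double cosets $\Phi\lambda_i\Sigma$. The groups $\lambda_i^{-1}\Phi\lambda_i\cap\Sigma$ are finite, hence trivial, and this gives uniqueness.
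\end{proof}

\section{Proof of Theorem \ref{main}}\label{end}

Let $X$ be a smooth compact complex hyperbolic surface with quadratic trace field.

Suppose first that $X$ is not of the first type. Then $\Gamma_0$ lies in a division algebra of degree three over $K$. If $X$ contained a closed totally geodesic complex curve, the stabilizer of a lift would generate a $K$-subalgebra that is noncommutative. It would also be proper, because it preserves a plane in $V_1$. A division algebra of prime degree has no such subalgebra.

Suppose next that $X$ is arithmetic and of the first type. Choose $w\in V$ that is positive at the given real place. By the theorem of Borel and Harish-Chandra, the disc of $w^\perp$ projects to a closed totally geodesic curve.

Finally, suppose that $X$ is nonarithmetic and of the first type. Then $\G$ is a noncompact special unitary group in three variables at the second real place, so $\G(k\otimes\rr)\cong\SU(2,1)\times\SU(2,1)$. Theorem \ref{higher} applies. The $Z_i$ are proper and of positive dimension, so they are Shimura curves. This proves Theorem \ref{main}. The last statement of Theorem \ref{higher} then gives Corollary \ref{criterion}. \qed

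\medskip

The nonarithmetic case does occur. The Deligne--Mostow lattice with weights $(3,3,3,7,8)/12$ is cocompact and nonarithmetic, and it preserves a hermitian form over $\qq(e^{\pi i/6})$ \cite{DM}. It has infinite index in the full integral unitary group and contains no parabolic elements. Nevertheless, by Theorem \ref{higher}, every isotropic line over that field is fixed by one of its loxodromic elements.

\end{document}
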